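\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\title[Stationary measures of zero-range processes]{Stationary measures of zero-range processes\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the attractive zero-range process on $\ZZ^d$ driven by an arbitrary random walk. For bounded jump rates, we prove that every stationary measure is a mixture of homogeneous product measures. This holds in every dimension, with no condition on the drift or the tails of the walk. Andjel (1982) had obtained it for recurrent walks and for nearest-neighbor walks on $\ZZ$. For unbounded rates, we show that an extremal stationary measure of finite flux is a product measure exactly when its suitably normalized jump rates are uniformly integrable. This includes measures that grow exponentially in space.

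The proofs compare two measures through an invariant law of their joint dynamics, under which the number of disagreements has zero drift. Averaging this drift along the reversed walk gives a finite speed of propagation, whatever the jump law. We use it to couple a stationary measure with its own translates.
\end{abstract}

\maketitle

\section{Introduction}

The zero-range process, introduced by Spitzer~\cite{Sp70}, is the Markov process on $\Omega=\NN^{\ZZ^d}$, $\NN=\{0,1,\ldots\}$, in which a site $x$ holding $k$ particles sends one of them to $x+z$ at rate $g(k)p(z)$. We assume that the rates satisfy
\begin{equation}\label{eq:g}
0=g(0)<g(1)\,,\qquad 0\le g(k+1)-g(k)\le K\quad(k\in\NN)\,,
\end{equation}
and that $p$ is a probability measure on $\ZZ^d$ such that
\begin{equation}\label{eq:p}
p(0)=0\,,\qquad \{z:p(z)>0\}\ \text{ generates the group }\ZZ^d\,.
\end{equation}

To construct the process, attach to each ordered pair $(x,y)$ an independent Poisson process on $\RR_+^2$ of intensity $p(y-x)$, its \emph{clock}. At a point $(t,a)$ of this clock, a particle moves from $x$ to $y$ if $a\le g(\eta_{t-}(x))$. For finitely many particles this defines an order-preserving flow. In general, $\eta_t$ is the increasing limit of the processes started from $\eta_0\one_{B_n}$, where $B_n=[-n,n]^d$. On the state spaces of~\cite{An82} this is the usual process.

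A law $\mu$ on $\Omega$ is \emph{stationary} if $\eta_0\sim\mu$ implies $\eta_t\sim\mu$ for all $t$. Its \emph{flux} is $\phi_\mu(x)=\int g(\eta(x))\,d\mu$. We write $\cI$ for the set of stationary measures whose flux is finite at every site. When $g$ is bounded, these are all the stationary measures.

Let $(X_n)$ be the reversed walk, which starts at $0$ and steps by $-z$ with probability $p(z)$. Put
\[
P\psi(x)=\EE\,\psi(x+X_1)=\sum_z p(z)\psi(x-z)\,,
\]
and call $\psi$ \emph{harmonic} if $P\psi=\psi$. Let $g_\infty=\sup g$. For $\psi:\ZZ^d\to[0,g_\infty)$, let $\nu_\psi$ be the product measure with marginals
\[
\nu_\psi(\eta(x)=k)\ \propto\ \frac{\psi(x)^k}{g(1)\cdots g(k)}\,.
\]
It is stationary when $\psi$ is harmonic. In particular this holds for constant $\psi\equiv\rho$, which gives the \emph{homogeneous} product measures $\nu_\rho$. The classical problem is whether there are any stationary measures besides mixtures of the $\nu_\psi$.

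Following work of Liggett~\cite{Li73} and Waymire~\cite{Wa80} on constant rates, Andjel~\cite{An82} determined the stationary measures under~\eqref{eq:g} in two cases: when the single-particle chain is recurrent, and when it is a nearest-neighbor walk on $\ZZ$ and $g$ is bounded. He also showed that translation-invariant stationary measures of finite density are mixtures of the $\nu_\rho$. Sethuraman~\cite{Se01} established extremality of the product measures under general conditions. Independent particles, $g(k)=k$, were treated by Liggett~\cite{Li78}. For recent progress on $\ZZ$ and on ladders, which extends to misanthrope processes, see~\cite{ABBS}. To our knowledge the problem has remained open for interacting particles driven by a transient walk in dimension $d\ge2$. This includes $g(k)=\one_{k\ge1}$ with simple random walk on $\ZZ^3$, or with a biased nearest-neighbor walk on $\ZZ^2$.

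The difficulty is that, for a transient walk, the disagreements between two coupled stationary processes might be replenished from infinity. For the exclusion process, inhomogeneous stationary measures do exist when the walk has a drift; see Bramson and Liggett~\cite{BL05}.

\subsection{Measures of bounded flux}

\begin{theorem}\label{thm:1}
Let $d\ge1$, and let $g$ and $p$ satisfy \eqref{eq:g}--\eqref{eq:p}.
\begin{enumerate}[(a)]
\item If $g$ is bounded, then the stationary measures are exactly the mixtures of $\{\nu_\rho:0\le\rho<g_\infty\}$.
\item For general $g$, every stationary measure under which $\{g(\eta(x)):x\in\ZZ^d\}$ is uniformly integrable is such a mixture.
\end{enumerate}
\end{theorem}

We write $\mu\preceq\mu'$ for stochastic domination.

\begin{corollary}\label{cor:1}
A stationary measure $\mu$ is a mixture of homogeneous product measures if $\sup_x\int\eta(x)^{1+\epsilon}d\mu<\infty$ for some $\epsilon>0$. If $g(k)/k\to0$, one may take $\epsilon=0$. Moreover, if the process starts from any law dominated by some $\nu_r$, then every limit point of its time-averaged laws is such a mixture.
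\end{corollary}

Theorem~\ref{thm:1} and Corollary~\ref{cor:1} are proved in \S\ref{sec:bounded} from the next proposition, whose proof is in \S\ref{sec:coupling}. Coupled processes always use the same clocks. A joint law is a \emph{stationary coupling} if it is preserved by this joint evolution. For two coupled processes set
\[
u_t(x)=\EE|\eta_t(x)-\xi_t(x)|\,,\qquad w_t(x)=\EE|g(\eta_t(x))-g(\xi_t(x))|\,,
\]
omitting $t$ in the stationary case. For $N\ge1$ let $J_N$ be a geometric variable on $\NN$ of mean $N$, independent of the walk, and put
\[
G_N\psi(x)=\EE\,\psi(x+X_{J_N})=\frac1{N+1}\sum_{n\ge0}\Big(\frac N{N+1}\Big)^nP^n\psi(x)\,.
\]

\begin{proposition}\label{prop:coupling}
Fix $r\in[0,g_\infty)$.
\begin{enumerate}[(a)]
\item In a stationary coupling of two members of $\cI$ we have $w\le Pw$. If $w=Pw$, then almost surely $\eta\le\xi$ or $\xi\le\eta$. If $w=0$, then $\eta=\xi$ almost surely.
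\item If the laws of $\eta_0$ and $\xi_0$ are dominated by $\nu_r$, then for all $x$ and $N$,
\begin{equation}\label{eq:speed}
\frac1N\int_0^N w_t(x)\,dt\le 2e^{K}\,G_Nu_0(x)\,.
\end{equation}
\item Given a stationary coupling of $\mu\in\cI$ and $\nu_r$, let $m(x)=\EE\,g(\eta(x)\wedge\xi(x))$. There is a stationary coupling $\zeta\le\eta$ in which $\eta\sim\mu$, the law of $\zeta$ is dominated by $\nu_r$, and
\[
\EE\,g(\zeta(x))\ge\lim_{n\to\infty}P^nm(x)\qquad\text{for all }x\,.
\]
\end{enumerate}
\end{proposition}

\begin{remark}
The plan of the proof is taken from Dembo, Lubetzky and Zhang~\cite{DLZ}. They compare a random simple graph with a random multigraph by running two switching chains together, passing to an invariant law of the pair, and using that the number of disagreements then has zero drift. They also pass between models through a bridge built from the minimum of two degree sequences; part~(c) plays that role here.

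For particle systems, stationary couplings and the comparison of a measure with its translates go back to Liggett~\cite{Li76}. Part~(a) is essentially Andjel's argument~\cite{An82}. Related couplings are used in one dimension in~\cite{MP95,BM06}. The additional ingredient is~\eqref{eq:speed}. It resembles Kru\v{z}kov's local $L^1$ estimate~\cite{Kr70}, with distance replaced by the number of steps of the reversed walk. This is why no moment of $p$ is needed.
\end{remark}

\subsection{Measures of growing flux}

By the Choquet--Deny theorem~\cite{CD60}, positive harmonic functions are mixtures of the exponentials $e^{\theta\cdot x}$ with $\sum_zp(z)e^{-\theta\cdot z}=1$. Thus, when $g$ is unbounded and the walk has a drift, there may be many inhomogeneous stationary product measures. Call $\mu\in\cI$ \emph{tempered} if
\begin{equation}\label{eq:tempered}
\Big\{\frac{g(\eta(x))}{1+\phi_\mu(x)}:x\in\ZZ^d\Big\}\quad\text{is uniformly integrable under }\mu\,.
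\end{equation}
This places no restriction on the growth of $\phi_\mu$. The following is proved in \S\ref{sec:growing}.

\begin{theorem}\label{thm:2}
Under \eqref{eq:g}--\eqref{eq:p}, an extremal element $\mu$ of $\cI$ is a product measure if and only if it is tempered. In that case $\mu=\nu_\phi$, where $\phi=\phi_\mu$ is harmonic.
\end{theorem}

\begin{remark}
For bounded $g$ the classification is complete. For unbounded $g$ we do not decide whether there are extremal stationary measures that fail~\eqref{eq:tempered} or have infinite flux. Our proof also uses the translations of $\ZZ^d$, so it does not cover general transient Markov chains.
\end{remark}

\section{Classification under a bounded flux}\label{sec:bounded}

The identity $\int g(\eta(x))F(\eta(x))\,d\nu_\psi=\psi(x)\int F(\eta(x)+1)\,d\nu_\psi$ shows that, under $\nu_\psi$,
\begin{equation}\label{eq:var}
\EE\,g(\eta(x))=\psi(x)\,,\qquad \operatorname{Var}g(\eta(x))\le K\psi(x)\,.
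\end{equation}
The measures $\nu_\psi$ increase stochastically with $\psi$. The density $D(\rho)=\int\eta(0)\,d\nu_\rho$ is finite, continuous and strictly increasing. Also $\nu_\rho(\eta(0)\le k)\to0$ as $\rho\uparrow g_\infty$, for each $k$.

We will use the following fact, obtained by truncating at $\pm M$ and letting $M\to\infty$: if real random variables $Z,Z'$ have the same law, then
\begin{equation}\label{eq:same}
\EE(Z'-Z)^+=\EE(Z'-Z)^-\in[0,\infty]\,.
\end{equation}
The next three lemmas are of a standard kind. We give proofs because we assume no moments of $p$ or of $\eta$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item If $\mu\in\cI$, then $\phi_\mu$ is harmonic. A process started from a law dominated by $\mu$ has finitely many jumps into and out of each site in bounded time, and obeys the jump rule at every clock point.
\item Let $\mu_1,\ldots,\mu_j\in\cI$. The laws on $\Omega^j$ whose $i$-th marginal is dominated by $\mu_i$, for each $i$, form a weakly compact set. The joint evolution acts on it as a semigroup of weakly continuous maps. In particular, limit points of time averages are stationary.
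\item If $\psi:\ZZ^d\to[0,g_\infty)$ is harmonic, then $\nu_\psi\in\cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the process started from $\eta_0\one_{B_n}$, the set of clock points producing a jump increases with $n$. Let $O_{xy}(t)$ be the limiting number of jumps from $x$ to $y$ by time $t$. By monotone convergence its mean is $p(y-x)\int_0^t\EE g(\eta_s(x))\,ds$, and
\[
\eta_t(x)+\sum_yO_{xy}(t)=\eta_0(x)+\sum_yO_{yx}(t)\,.
\]
If $\eta_0\sim\mu$, the sum on the left has mean $t\phi_\mu(x)<\infty$. By~\eqref{eq:same} the sum on the right has the same mean, so $P\phi_\mu=\phi_\mu$. For a dominated initial law the counts are smaller. Since they are finite, the path at each site up to time $t$ agrees with that of the $n$-th approximation for large $n$.

(b) Consider two adapted processes that obey the jump rule on a finite set $B$, agree there at time $0$, and have flux at most a harmonic function $\psi$ at all times. A disagreement at $x\in B$ can only be created by an arrival in exactly one of them. Hence $u_t(x)\le\int_0^tPw_s(x)\,ds$ on $B$. Since $w_t\le Ku_t$ and $w_t\le2\psi$,
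\[
w_t\le2\psi\one_{B^c}+K\int_0^tPw_s\,ds\,.
\]
Iterating gives $w_t\le2e^{KtP}(\psi\one_{B^c})$, and so
\begin{equation}\label{eq:local}
u_t(x)\le2t\,Pe^{KtP}(\psi\one_{B^c})(x)\qquad(x\in B)\,.
\end{equation}
The right side tends to $0$ as $B\uparrow\ZZ^d$, by dominated convergence. Thus the finite approximations converge uniformly over the initial laws in question. Each approximation depends on finitely many initial coordinates, which gives continuity. The bound also gives uniqueness among solutions of flux at most $\psi$, and hence the semigroup property. Compactness follows from domination.

(c) Define an open system $\eta^B$ on a box $B$ as follows. Particles leaving $B$ are deleted. For $y\notin B$, the clocks out of $y$ insert particles into $B$ at the points with $a\le\psi(y)$. As $\psi$ solves the traffic equations, the restriction of $\nu_\psi$ to $B$ is stationary for $\eta^B$, by Jackson's product formula~\cite{Ja63}.

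Start from $\eta_0\sim\nu_\psi$. For $B\supset B_n$, the process started from $\eta_0\one_{B_n}$ stays below $\eta^B$ until one of its particles leaves $B$. Letting $B\uparrow\ZZ^d$ and then $n\to\infty$ shows that the law of $\eta_t$ is dominated by $\nu_\psi$. Its jump counts are therefore finite, as in~(a). Now~\eqref{eq:local} applies to $\eta$ and $\eta^B$, with $\psi(y)$ as the rate of the latter at $y\notin B$. It gives $\eta_t\sim\nu_\psi$.
\end{proof}

\begin{lemma}\label{lem:harm}
If $\phi\ge0$ is harmonic, there is a constant $c=c(\phi)\le\inf\phi$ such that $\phi(x+X_n)\to c$ almost surely, for every $x$. In particular, bounded harmonic functions are constant.
\end{lemma}

\begin{proof}
The nonnegative martingale $\phi(x+X_n)$ converges. By the Hewitt--Savage law its limit is a constant $c(x)$, and $c(x)\le\phi(x)$ by Fatou's lemma. Conditioning on the first step gives $c(x)=c(x-z)$ whenever $p(z)>0$. Now use~\eqref{eq:p}.
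\end{proof}

Write $(\tau_z\eta)(x)=\eta(x+z)$.

\begin{lemma}\label{lem:invariant}
Let $\pi\preceq\nu_r$ be stationary and translation invariant.
\begin{enumerate}[(a)]
\item $\pi$ is a mixture of $\{\nu_\rho:\rho\le r\}$.
\item If $\eta_0\sim\pi$ and $\xi_0=\tau_e\eta_0$ for some $e\in\ZZ^d$, then $u_t(x)\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write the spatial density of $\eta\sim\pi$ as $D(\Phi)$, with $\Phi\le r$. Fix $\rho$. Time averaging the product coupling yields a stationary, translation-invariant coupling of $\pi$ and $\nu_\rho$. Its $w$ is constant, so the pair is ordered by Proposition~\ref{prop:coupling}(a). Comparing densities, $\xi\le\eta$ on $\{\Phi>\rho\}$ and $\eta\le\xi$ on $\{\Phi<\rho\}$.

Since $\nu_\rho$ is ergodic under translations, conditioning on a translation-invariant event does not change the law of $\xi$. Hence
\[
\nu_\rho\preceq\pi(\,\cdot\mid\Phi\in I)\preceq\nu_{\rho'}
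\]
for every interval $I\subset(\rho,\rho')$ of positive probability. For $\rho=0$ the lower bound is trivial, and $I$ may then contain $0$. Partitioning $[0,r]$ into short intervals proves~(a).

(b) By (a) and bounded convergence, we may take $\pi=\nu_\rho$. The joint law is translation invariant at all times, so $u_t(x)$ does not depend on $x$. By~\eqref{eq:drift} below it is nonincreasing in $t$. A limit point of the time averages is an ordered, translation-invariant coupling of $\nu_\rho$ with itself. Both coordinates have density $D(\rho)$ almost surely, so they are equal. Thus $u_t\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:1}}]
Step~I treats measures dominated by some $\nu_r$. Step~II places a mixture of homogeneous product measures below any tempered measure. Step~III shows that, under our hypotheses, the two agree.

\medskip\noindent\textbf{Step I.} \emph{A stationary measure $\mu\preceq\nu_r$ is a mixture of $\{\nu_\rho:\rho\le r\}$.}

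By Lemma~\ref{lem:invariant}(a), it suffices to show that $\tau_e\mu=\mu$ for each $e\in\ZZ^d$. The measures
\[
\mu_N=\sum_y\PP(X_{J_N}=y)\,\tau_y\mu
\]
are stationary and dominated by $\nu_r$. Pass to a subsequence along which $\mu_N$ converges to some $\pi$. By Lemma~\ref{lem:basic}(b), $\pi$ is stationary, and $\pi\preceq\nu_r$.

The laws of $J_N$ and $J_N+1$ are asymptotically equal in total variation, so $\pi=\sum_zp(z)\tau_{-z}\pi$. For bounded measurable $F$, the function $x\mapsto\int F\,d\tau_x\pi$ is therefore harmonic, hence constant. So $\pi$ is translation invariant.

For an initial law $\alpha$, let $u^\alpha_t$ and $w^\alpha_t$ refer to the pair started from $\eta_0\sim\alpha$ and $\xi_0=\tau_e\eta_0$. Fix $s>0$. By translation covariance and linearity in $\alpha$,
\[
G_Nu^\mu_s(x)=u^{\mu_N}_s(x)\longrightarrow u^\pi_s(x)\,.
\]
The convergence follows from Lemma~\ref{lem:basic}(b), with uniform integrability supplied by $\nu_r$. Apply~\eqref{eq:speed} from time $s$ on. As $w^\mu_t\le2r$, we get along the subsequence
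\[
\limsup_{N}\frac1N\int_0^Nw^\mu_t(x)\,dt\le2e^Ku^\pi_s(x)\,.
\]
The right side tends to $0$ as $s\to\infty$, by Lemma~\ref{lem:invariant}(b). A limit point of the corresponding time averages is thus a stationary coupling of $\mu$ and $\tau_e\mu$ with $w=0$. By Proposition~\ref{prop:coupling}(a), $\mu=\tau_e\mu$.

\medskip\noindent\textbf{Step II.} \emph{Let $\mu\in\cI$ be tempered, $\phi=\phi_\mu$ and $c=c(\phi)$. There is a stationary coupling $\zeta\le\eta$ in which $\eta\sim\mu$, the law of $\zeta$ is a mixture of homogeneous product measures, and $\EE\,g(\zeta(x))\ge c$.}

Fix $\epsilon>0$. We claim that there is $r<g_\infty$ such that, in every coupling of $\eta\sim\mu$ and $\xi\sim\nu_r$,
\begin{equation}\label{eq:excess}
\EE\big(g(\eta(x))-g(\xi(x))\big)^+\le\epsilon\qquad\text{whenever }\phi(x)\le c+1\,.
\end{equation}
If $g$ is bounded, the left side is at most $g_\infty-r$. Otherwise it is at most
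\[
\EE\big[g(\eta(x));\,g(\eta(x))>a\big]+a\,\nu_r\big(g(\xi(0))\le a\big)\,.
\]
We make the first term small by choosing $a$ according to~\eqref{eq:tempered}. We then make the second small by choosing $r$ according to~\eqref{eq:var}. This proves the claim.

Take a stationary coupling of $\mu$ and $\nu_r$. The function $m\ge0$ of Proposition~\ref{prop:coupling}(c) equals $\phi$ minus the left side of~\eqref{eq:excess}. Since $\phi(x+X_n)\to c$, Fatou's lemma gives $\lim_nP^nm(x)\ge c-\epsilon$. The proposition then provides a stationary coupling $\zeta\le\eta$ with $\EE g(\zeta(x))\ge c-\epsilon$, in which the law of $\zeta$ is dominated by $\nu_r$. By Step~I that law is a mixture of homogeneous product measures.

Let $\epsilon\to0$ and take a limit point of these couplings. It is stationary by Lemma~\ref{lem:basic}(b). The fluxes converge, because $g(\zeta(x))\le g(\eta(x))$. Finally, the mixing measures are tight in $[0,g_\infty)$, because $\zeta(0)\le\eta(0)$ and $\nu_\rho$ escapes to infinity as $\rho\uparrow g_\infty$. So the limit law of $\zeta$ is again such a mixture.

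\medskip\noindent\textbf{Step III.} Under the hypothesis of (b), $\mu$ is tempered and $\phi_\mu$ is bounded. By Lemma~\ref{lem:harm}, $\phi_\mu\equiv c$. In the coupling of Step~II we then have
\[
w(x)=c-\EE g(\zeta(x))\le0\,,
\]
so $\zeta=\eta$ by Proposition~\ref{prop:coupling}(a). This proves~(b). Part~(a) follows from~(b) and Lemma~\ref{lem:basic}(c).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:1}}]
Since $g(k)\le Kk$, each of the two moment conditions makes $\{g(\eta(x))\}$ uniformly integrable. For the last assertion, the limit points are stationary and dominated by $\nu_r$, by Lemma~\ref{lem:basic}. So Step~I applies to them.
\end{proof}

\section{The drift of the disagreements: Proof of Proposition~\ref{prop:coupling}}\label{sec:coupling}

Only clock points used by exactly one of the two processes change $\eta-\xi$. Such a jump leaves a site at which the jumping process has more particles, so it lowers $|\eta-\xi|$ there by one. At the target site it raises $|\eta-\xi|$ by one, unless the other process has more particles there, in which case it lowers it by one. Therefore
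\begin{equation}\label{eq:drift}
\EE\big[\,|\eta_t(x)-\xi_t(x)|-|\eta_0(x)-\xi_0(x)|\,\big]=\int_0^t(Pw_s-w_s-2a_s)(x)\,ds\,.
\end{equation}
Here $a_s$ is the rate of annihilations: with $\Delta_s=\eta_s-\xi_s$,
\[
a_s(x)=\sum_zp(z)\,\EE\Big[|g(\eta_s(x-z))-g(\xi_s(x-z))|\,;\ \Delta_s(x-z)\Delta_s(x)<0\Big]\,.
\]

\medskip\noindent\emph{Part (a).} In a stationary coupling the left side of~\eqref{eq:drift} vanishes, by~\eqref{eq:same}. Hence
\begin{equation}\label{eq:zero}
Pw-w=2a\ge0\,.
\end{equation}

Fix a finite $\Lambda\subset\ZZ^d$, and call a value of $(\eta,\xi)$ on $\Lambda$ \emph{possible} if it has positive probability. A value reached from a possible one by a transition of positive rate is possible. Indeed, paths on $\Lambda$ are piecewise constant, so the stationary process spends positive expected time at the new value.

Suppose that $\eta(x)>\xi(x)$ in a possible value, that $p(z)>0$, and that $x,x+z\in\Lambda$. Perform $\xi(x)$ common jumps from $x$ to $x+z$. This leaves $\eta-\xi$ unchanged and gives a possible value with $\eta(x)>0=\xi(x)$. Thus $w(x)>0$. By symmetry, $w=0$ forces $\eta=\xi$.

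Now let $w=Pw$, so that $a=0$. In the value just reached we must have $\eta(x+z)\ge\xi(x+z)$, since otherwise $a(x+z)>0$. One further jump, of $\eta$ alone, gives a possible value with $\eta(x+z)>\xi(x+z)$. Every site of $\Lambda$ that had $\eta<\xi$ still has it. The same holds with $\eta$ and $\xi$ interchanged.

Suppose that $\eta(x)>\xi(x)$ and $\eta(y)<\xi(y)$ occur together with positive probability. By~\eqref{eq:p}, there are paths from $x$ and from $y$, with steps in the support of $p$, that end at the same site $v$. Take $\Lambda$ to contain both. Move the first disagreement along its path, and then the second along its path. This gives a possible value with both $\eta(v)>\xi(v)$ and $\eta(v)<\xi(v)$, which is absurd. So the pair is ordered.

\medskip
The remaining parts rest on a deterministic inequality.

\begin{lemma}\label{lem:speed}
Let $u_t,w_t,A$ be nonnegative functions on $\ZZ^d$, measurable in $t$ and bounded uniformly in $t\le T$. Suppose that $w_t\le Ku_t$ and
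\[
u_t\le u_0+\int_0^t(Pw_s-w_s+A)\,ds\qquad(t\le T)\,.
\]
Then, for every $N\ge1$,
\[
\int_0^Tw_t\,dt\le e^{KT/N}(N+1)\,G_N(u_0+TA)\,.
\]
\end{lemma}

\begin{proof}
Put $\Gamma=(N+1)G_N=\sum_n(\frac N{N+1})^nP^n$. Summation by parts gives
\[
\Gamma(Pw-w)=-w+\tfrac1N(\Gamma w-w)\le-w+\tfrac KN\,\Gamma u\,.
\]
Hence, at each site, $F(t)=\Gamma u_t+\int_0^tw_s\,ds$ satisfies
\[
F(t)\le\Gamma(u_0+TA)+\frac KN\int_0^tF(s)\,ds\,.
\]
Gr\"onwall's inequality completes the proof.
\end{proof}

\noindent\emph{Part (b).} Here $u_t\le2D(r)$ and $w_t\le2r$. By~\eqref{eq:drift}, Lemma~\ref{lem:speed} applies with $A=0$. Take $T=N$.

\medskip\noindent\emph{Part (c).} We have $2m=\phi_\mu+r-w$, with $w$ as in~\eqref{eq:zero}. So $A:=m-Pm\ge0$. As $0\le m\le r$, the limit $m_\infty=\lim_nP^nm$ exists, and $\sum_nP^nA=m-m_\infty$.

Start a third process from $\zeta_0=\eta_0\wedge\xi_0$. By monotonicity $\zeta_t\le\eta_t\wedge\xi_t$. Define
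\[
\tilde u_t(x)=\EE[\eta_t(x)\wedge\xi_t(x)-\zeta_t(x)]\,,\qquad
\tilde w_t(x)=m(x)-\EE g(\zeta_t(x))\,.
\]
These functions are bounded and nonnegative, with $\tilde w_t\le K\tilde u_t$ and $\tilde u_0=0$. The mean of $\eta_t(x)\wedge\xi_t(x)$ is constant in time, while $\EE\zeta_t(x)$ has derivative $(P-I)(m-\tilde w_t)(x)$. Thus
\[
\tilde u_t=\int_0^t(P\tilde w_s-\tilde w_s+A)\,ds\,.
\]
Apply Lemma~\ref{lem:speed} and let $N\to\infty$ with $T$ fixed. This gives $\frac1T\int_0^T\tilde w_t\,dt\le m-m_\infty$, that is,
\[
\frac1T\int_0^T\EE g(\zeta_t(x))\,dt\ge m_\infty(x)\,.
\]
Any limit point, as $T\to\infty$, of the time-averaged laws of $(\zeta_t,\eta_t)$ is the required coupling. The fluxes converge because the laws of $\zeta_t$ are dominated by $\nu_r$. \qed

\section{Analysis of growing fluxes}\label{sec:growing}

Fix $\mu\in\cI$ and write $\phi=\phi_\mu$ and $c=c(\phi)$. On $\{\phi>0\}$, let $(Y_n)$ be the Markov chain that moves from $x$ to $x-z$ with probability $p(z)\phi(x-z)/\phi(x)$. Denote its transition operator by $\hat P$, and its law and expectation by $\hat\PP_x$ and $\hat\EE_x$. Set
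\[
S=\sum_{n\ge0}\phi(Y_n)^{-1/2}\,,\qquad \cA=\{S<\infty\}\,.
\]
Off $\cA$ the chain sees the constant flux $c$, which Step~II controls. On $\cA$ it sees fluxes so large that the fluctuations of the clocks are negligible. The next two lemmas make this precise.

\begin{lemma}\label{lem:dichotomy}
Almost surely, either $\cA$ holds, or $c>0$ and $\phi(Y_n)\to c$.
\end{lemma}

\begin{proof}
The law of the first $n$ steps of $Y$ has density $\phi(x+X_n)/\phi(x)$ with respect to that of $X$. So the steps of $Y$ are exchangeable. By de Finetti's theorem they are i.i.d.\ given their empirical law $q$. Let $\check p$ be the step law of $X$.

Given $q=\check p$, the chain has the law of $x+X$, so $\phi(Y_n)\to c$. If this event has positive probability then $c>0$, since $1/\phi(Y_n)$ is a nonnegative supermartingale and hence has a finite limit.

For $z\in\ZZ^d$ and rational $\delta>0$, let $F_n$ be the event that the frequency of $z$ among the first $n$ steps differs from $\check p(z)$ by more than $\delta$. By Hoeffding's inequality and the formula for the density,
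\[
\hat\PP_x\big(F_n,\ \phi(Y_n)\le e^{\delta^2n}\big)\le2e^{-\delta^2n}/\phi(x)\,.
\]
On $\{q\ne\check p\}$, for some $z$ and $\delta$ the event $F_n$ holds for all large $n$. By Borel--Cantelli, $\phi(Y_n)$ then grows exponentially, and $\cA$ holds.
\end{proof}

\begin{lemma}\label{lem:fluid}
Suppose that $\mu$ is extremal and tempered, and let $V(x)=\int|g(\eta(x))-\phi(x)|\,d\mu$. Then $V(Y_n)/\phi(Y_n)\to0$ almost surely on $\cA$.
\end{lemma}

\begin{proof}
Extend the stationary process to all $t\in\RR$. Extend $g$ to $\RR$ by linear interpolation, with $g=0$ on the negative axis. Below, $C$ depends only on $K$.

Fix $x$ with $\phi(x)>0$, and write $\phi$ for $\phi(x)$ in formulas at this site. The outflow and inflow rates
\[
f_t=g(\eta_t(x))\,,\qquad I_t=\sum_zp(z)g(\eta_t(x-z))
\]
both have mean $\phi$. We have $d\eta_t(x)=(I_t-f_t)\,dt+dM_t$, where the martingale $M$ has predictable quadratic variation $(I_t+f_t)\,dt$. Put
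\[
L_t=\int_{-\infty}^te^{s-t}\,dM_s\,,\qquad Q_t=\eta_t(x)-L_t\,.
\]
Then $\EE L_t^2=\phi$, and $Q$ is stationary and absolutely continuous. With $\varepsilon_t=L_t+g(Q_t)-f_t$,
\begin{equation}\label{eq:ode}
\dot Q_t=I_t-g(Q_t)+\varepsilon_t\,,\qquad
\EE|\varepsilon_t|+\EE|g(Q_t)-f_t|\le C\sqrt\phi\,.
\end{equation}
By~\eqref{eq:same}, an absolutely continuous stationary process with integrable derivative has mean derivative zero. We apply this to two functions of $Q$.

\smallskip
First take $|Q_{t+s}-Q_t|$, for fixed $s$. Since $g$ is nondecreasing, its derivative is almost everywhere at most
\[
|I_{t+s}-I_t|-|g(Q_{t+s})-g(Q_t)|+|\varepsilon_{t+s}-\varepsilon_t|\,.
\]
Let $W_s(x)=\EE|f_s-f_0|/\phi(x)$, which lies in $[0,2]$. Taking expectations and using~\eqref{eq:ode} gives
\begin{equation}\label{eq:W}
W_s\le\hat PW_s+C\phi^{-1/2}\,.
\end{equation}

Next take $\int_0^{Q_t}\Psi'(g(v)/\phi)\,dv$, where $\Psi(v)=\sqrt{1+v^2}$. This gives $\EE[\Psi'(g(Q_0)/\phi)\,\dot Q_0]=0$. Put
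\[
b(v,v')=\Psi(v')-\Psi(v)-\Psi'(v)(v'-v)\ge0\,,
\]
and define
\[
\beta(x)=\EE\,b\big(g(Q_0)/\phi,\ I_0/\phi\big)\,,\qquad H(x)=\EE\Psi(f_0/\phi)\in[1,2]\,.
\]
Jensen's inequality gives $\EE\Psi(I_0/\phi)\le\hat PH(x)$. Since $|\Psi'|\le1$, we deduce from~\eqref{eq:ode} that
\begin{equation}\label{eq:beta}
\beta\le\hat PH-H+C\phi^{-1/2}\,.
\end{equation}

\smallskip
Let $T_a$ be the first $n$ with $\sum_{i\le n}\phi(Y_i)^{-1/2}>a$. By~\eqref{eq:beta} and optional stopping,
\[
\hat\EE_x\sum_{n<T_a}\beta(Y_n)\le1+Ca\,.
\]
So, almost surely on $\cA$, we have $\beta(Y_n)\to0$ and $\phi(Y_n)\to\infty$.

Consider any sequence of sites along which $\beta\to0$ and $\phi\to\infty$. By~\eqref{eq:tempered} and~\eqref{eq:ode}, the variables $g(Q_0)/\phi$ are uniformly integrable along it. For $0\le v'\le v$ we have $b(v,v')\ge\frac12\Psi''(v)(v-v')^2$. Hence $(g(Q_0)-I_0)^+/\phi\to0$ in probability. This variable is at most $g(Q_0)/\phi$, so it also tends to $0$ in mean. As $f_0$ and $I_0$ have equal means,
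\[
\EE|I_0-f_0|=2\,\EE(f_0-I_0)^+=o(\phi)\,.
\]
Moreover,
\[
\EE|f_s-f_0|\le K\,\EE|\eta_s(x)-\eta_0(x)|\le K\big(s\,\EE|I_0-f_0|+\sqrt{2s\phi}\,\big)\,.
\]
We conclude that $W_s(Y_n)\to0$ almost surely on $\cA$, for each fixed $s$.

\smallskip
Now apply optional stopping to~\eqref{eq:W} at time $n\wedge T_1$, and let $n\to\infty$. Since $\{T_1<\infty\}=\{S>1\}$, we obtain
\[
W_s(x)\le2\,\hat\PP_x(S>1)+C\,\hat\EE_x[S\wedge1]\le(C+2)\,\hat\EE_x[S\wedge1]\,.
\]
This bound does not depend on $s$. Since $\mu$ is extremal, the process is ergodic in time, and so
\[
\frac{V(x)}{\phi(x)}=\lim_{T\to\infty}\frac1{\phi(x)}\,\EE\Big|f_0-\frac1T\int_0^Tf_s\,ds\Big|\le(C+2)\,\hat\EE_x[S\wedge1]\,.
\]
Finally, $\hat\EE_{Y_n}[S\wedge1]$ is the conditional expectation of $1\wedge\sum_{i\ge n}\phi(Y_i)^{-1/2}$ given $Y_0,\ldots,Y_n$. By dominated convergence for conditional expectations, it tends to $\one_{\cA^c}$ almost surely.
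\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:2}}]
Suppose first that $\mu\in\cI$ is a product measure. The inflow rate at $x$ is then independent of $\eta(x)$. Equating the rates of crossings between $k-1$ and $k$ gives
\[
\phi(x)\,\mu(\eta(x)=k-1)=g(k)\,\mu(\eta(x)=k)\,.
\]
So $\mu=\nu_\phi$, which is tempered by~\eqref{eq:var}.

Conversely, let $\mu$ be extremal and tempered. If $g$ is bounded, Theorem~\ref{thm:1}(a) applies, so assume that $g_\infty=\infty$.

We first show that $\nu_c\preceq\mu$. Take the coupling $\zeta\le\eta$ of Step~II. Let $\Phi$ be the parameter of the mixture, read off from the spatial density of $\zeta$. It is constant in time, because each $\nu_\rho$ is stationary. Also $\EE\Phi\ge c$, so the event $\{\Phi\ge c\}$ has positive probability. Conditioning on it gives another stationary coupling. Its $\eta$-marginal is stationary and bounded by a multiple of $\mu$, so it equals $\mu$ by extremality. Its $\zeta$-marginal dominates $\nu_c$. Hence $\nu_c\preceq\mu$.

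Since $c\le\phi$, also $\nu_c\preceq\nu_\phi$. By time averaging, there is a stationary triple $(\zeta,\eta,\xi)$ with marginals $\nu_c,\mu,\nu_\phi$ and $\zeta\le\eta\wedge\xi$. Let $w(x)=\EE|g(\eta(x))-g(\xi(x))|$. Comparing both terms with $g(\zeta(x))$, or else with $\phi(x)$ by means of~\eqref{eq:var}, gives
\[
w\le2(\phi-c)\qquad\text{and}\qquad w\le V+\sqrt{K\phi}\,.
\]
By Lemmas~\ref{lem:dichotomy} and~\ref{lem:fluid}, $w(Y_n)/\phi(Y_n)\to0$ almost surely. By Proposition~\ref{prop:coupling}(a), this sequence is a submartingale, and it is bounded by $2$. So $w=0$ on $\{\phi>0\}$, and trivially $w=0$ elsewhere. Proposition~\ref{prop:coupling}(a) now gives $\eta=\xi$, that is, $\mu=\nu_\phi$.
\end{proof}

\end{document}
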